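\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cW}{\mathcal W}
\newcommand{\hT}{\widehat T}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\sg}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\conn}[1]{\overset{#1}{\longleftrightarrow}}
\newcommand{\absn}[1]{\big\|\,|#1|\,\big\|}

\begin{document}

\title[Real analyticity for the free Ising state]
{Real analyticity for the free Ising state across the critical point}
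\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{82B20, 60K35, 20F67}

\begin{abstract}
The absence of complex zeros for ferromagnetic Ising models in zero field
is characterized in terms of the two-point function. The partition
functions of all finite volumes remain non-zero under all small complex
perturbations of the couplings if and only if this function is a bounded
operator on $\ell^2$. No assumption on degrees, symmetry or uniqueness of
the Gibbs state is made. The proof rests on an exponential bound for the
clusters of double random currents.

It follows that the state with free boundary conditions is real analytic
in the temperature up to the $\ell^2$ threshold. As our main application,
this state has no singularity at the critical point on any Cayley graph
of a non-elementary hyperbolic group.
\end{abstract}

\maketitle

\section{Introduction}

Yang and Lee \cite{YL52} traced phase transitions to the complex zeros of
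partition functions, and Fisher \cite{Fi65} carried this idea over from
the magnetic field to the temperature. For the ferromagnetic Ising model
on $\Z^d$, analyticity of the pressure in the entire high temperature
phase is a theorem of Ott \cite{Ott20}. On graphs of degree at most
$\Delta$, the zeros avoid a neighborhood of the uniqueness interval of
the $\Delta$-regular tree \cite{LSS19}, and explicit zero-free regions
can be found in \cite{BB21, PRS}.

On nonamenable graphs the loss of uniqueness at the critical inverse
temperature $\beta_c$ need not be the end of analyticity. On a regular
tree, the correlations of the \emph{free state}, the limit of the finite
systems without boundary condition, are powers of $\tanh\beta$ and show
no trace of $\beta_c$; see \cite{Eg74}. For hyperbolic tilings
\cite{Wu00} and for highly nonamenable graphs \cite{Sc01} there is an
interval above $\beta_c$ in which the free state differs from the average
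of the plus and minus states. This raises the question whether the free
state is singular at $\beta_c$ on such graphs. To our knowledge it has
been open, except where an exact solution or a convergent high
temperature expansion reaches $\beta_c$. We answer it for all hyperbolic
groups; a more complete statement is Theorem~\ref{thm main}.

\begin{thm}\label{thm intro 1}
Consider the nearest neighbor Ising model on a Cayley graph of a
non-elementary hyperbolic group, with respect to any finite generating
set. There exists $\beta_*>\beta_c$ such that every correlation function
$\langle\sg_{x_1}\cdots\sg_{x_k}\rangle_\beta$ of the free state is a
real analytic function of $\beta\in[0,\beta_*)$.
\end{thm}

At and above $\beta_c$ the correlations are not summable, and above
$\beta_c$ the boundary condition is felt at any distance. So the weak
mixing on which \cite{Ott20} relies is not available. What survives is
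that the two-point function is a bounded operator on $\ell^2$. The
corresponding condition for percolation was introduced by Hutchcroft
\cite{Hu19, Hu20}. Our main tool says that, for an arbitrary ferromagnet,
this condition alone controls the complex zeros.

To state it, let $V$ be a countably infinite set. A \emph{coupling} is a
complex symmetric matrix $W=(W_{xy})_{x,y\in V}$ with zero diagonal. It
is \emph{ferromagnetic} if its entries are non-negative. We write $|W|$
for the matrix with entries $|W_{xy}|$ and $\|\cdot\|$ for the operator
norm on $\ell^2(V)$. The partition function of a finite set $U\subset V$
is
\begin{equation}\label{def Z}
Z_U(W)=2^{-|U|}\sum_{\sg\in\{-1,1\}^U}
\exp\Big(\sum_{\{x,y\}\subset U}W_{xy}\sg_x\sg_y\Big).
\end{equation}
If $J$ is ferromagnetic, the correlations of these finite systems
increase with $U$ to those of the free state $\langle\cdot\rangle_J$. Put
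$T_J(x,y)=\langle\sg_x\sg_y\rangle_J$.

\begin{thm}\label{thm intro 2}
Let $J$ be a ferromagnetic coupling with $\|J\|<\infty$. The following
are equivalent.
\begin{enumerate}
\item[(a)] $\|T_J\|<\infty$.
\item[(b)] There exists $\delta>0$ such that $Z_U(J+K)\neq0$ for every
finite $U\subset V$ and every complex coupling $K$ with
$\absn{K}\le\delta$.
\end{enumerate}
If \textup{(a)} holds, one can take
$\delta=10^{-7}(1+\|J\|)^{-4}\|T_J\|^{-5}$. If \textup{(b)} holds with
$\delta\le1$, then $\|T_J\|\le128\,\delta^{-3}$.
\end{thm}

The implication (a)$\Rightarrow$(b) comes from Theorem~\ref{thm finite},
which concerns a single finite system and gives a better radius.
Theorem~\ref{thm analyticity} deduces real analyticity of the free state
and of the pressure up to the $\ell^2$ threshold, on any graph. For
Theorem~\ref{thm intro 1} we must also know that this threshold exceeds
$\beta_c$. This is the Ising counterpart of the main theorem of
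\cite{Hu19}; having no reference for it, we prove it in
Section~\ref{sec hyperbolic}.

Theorem~\ref{thm intro 2} is a characterization in the spirit of the
complete analyticity of Dobrushin and Shlosman \cite{DS87}, but it
reaches into the phase of non-uniqueness. A related real variable result
is due to Bauerschmidt and Dagallier \cite{BD24}, who derive a
log-Sobolev inequality from a bound on the susceptibility. Other results
beyond the uniqueness regime are recent: \cite{BHLLR} excludes zeros for
disordered antiferromagnets up to the Kesten--Stigum threshold, and
\cite{MR26, Yi26} study the free energy under spectral conditions on $J$
itself. The condition (a) involves neither randomness nor smallness of
$J$.

The proof uses the random currents of \cite{GHS70, Ai82}. We compare the
complex system with a real one by an induction on the volume, as in
\cite{DS87}. The two systems are matched outside one cluster of a double
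current, in the manner of disagreement percolation \cite{vdB93}; see
\cite{LWYY} for another route from couplings to zero-freeness. The main
point is that this cluster has an exponential tail as soon as
$\|T_J\|<\infty$ (Proposition~\ref{prop tail}). For percolation such
tails come from the tree graph inequalities of \cite{AN84}. Their place
is taken here by a differential inequality, in which each new point is
attached to the explored region by a pair of backbones.

\section{General setting}\label{sec setting}

Up to and including Section~\ref{sec finite}, the set $V$ is finite. The
letter $e$ stands for a pair $\{x,y\}$ of distinct points. We write
$Z=Z_V$, and $W|_U$ for the coupling that equals $W$ on the pairs
contained in $U$ and vanishes on the others. Thus $Z_U(W)=Z(W|_U)$ and
$Z_\emptyset=1$. Inequalities between matrices are meant entrywise, and
$\one_u$ is the unit vector at $u$. The norm of a vector is the Euclidean
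one. We use the classical inequalities of Griffiths (see \cite{FV17}) and
of Lebowitz \cite{Le74}.

\begin{fact}\label{fact ineq}
Let $J$ be ferromagnetic, $T=T_J$ and $\sg_A=\prod_{x\in A}\sg_x$. Each
$\langle\sg_A\rangle_J$ is non-negative and non-decreasing in the entries
of $J$. For all $x,y,u,v\in V$ we have $T(x,y)\ge T(x,u)T(u,y)$ and
\[
\langle\sg_x\sg_y\sg_u\sg_v\rangle_J-T(x,y)T(u,v)
\le T(x,u)T(y,v)+T(x,v)T(y,u).
\]
\end{fact}

All our estimates depend on two constants only.

\begin{dfn}\label{dfn bounded}
A ferromagnetic coupling $J$ is \emph{$(M,B)$--bounded} if
\[
\|T_J\|\le M,\qquad \|T_J\one_u\|^2\le B,\qquad \|T_JJ\one_u\|^2\le B
\qquad\text{for all }u\in V.
\]
\end{dfn}

Since $T_J(u,u)=1$, necessarily $M,B\ge1$. By Fact~\ref{fact ineq} the
property passes to every $J'$ with $0\le J'\le J$.

\begin{exam}\label{exam}
Here are three ways to obtain these constants.
\begin{enumerate}
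\item[(i)] One can always take $M=\|T_J\|$ and $B=(1+\|J\|)^2M^2$.
\item[(ii)] If the rows of $J$ have sum at most $L$, one can take
\[
M=\max_x\sum_yT_J(x,y),\qquad B=(1+L)^2\max_x\sum_yT_J(x,y)^2 .
\]
These are the susceptibility and a multiple of the bubble diagram.
\item[(iii)] If $\|J\|<1$, then $\|T_J\|\le(1-\|J\|)^{-1}$ by the next
lemma, however large the row sums of $J$ may be.
\end{enumerate}
\end{exam}

\begin{lem}\label{lem stable}
Let $J$ be $(M,B)$--bounded and let $Q$ be ferromagnetic with
$M\|Q\|<1$. Then $\|T_{J+Q}\|\le M/(1-M\|Q\|)$. If $M\|Q\|\le\frac12$,
then $J+Q$ is $(2M,9B)$--bounded.
\end{lem}

\begin{proof}
Put $q=\|Q\|$ and $T_s=T_{J+sQ}$. By the Lebowitz inequality,
$\frac{d}{ds}T_s\le T_sQT_s$, so that
\[
0\le T_s\le T_0+\int_0^sT_rQT_r\,dr .
\]
Taking norms and comparing with the solution of $m'=qm^2$, we get
$\|T_s\|\le M/(1-sqM)$. For a vector $f\ge0$ it follows that
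\[
\|T_sf\|\le\|T_0f\|+\int_0^s\frac{qM}{1-rqM}\,\|T_rf\|\,dr ,
\]
and Gronwall's lemma gives $\|T_1f\|\le\|T_0f\|/(1-qM)$. If
$qM\le\frac12$, we obtain $\|T_1\one_u\|\le2\sqrt B$ and
$\|T_1(J+Q)\one_u\|\le2\sqrt B+2Mq\le3\sqrt B$.
\end{proof}

In Sections~\ref{sec currents} to~\ref{sec complex} we fix an
$(M,B)$--bounded coupling $J$ and put
\begin{equation}\label{def That}
T=T_J,\qquad \ka=\frac1{2M},\qquad
\hT=\sum_{r\ge0}\ka^rT^{r+1}=(I-\ka T)^{-1}T .
\end{equation}
The matrix $\hT$ is symmetric and non-negative. Since
$\|(I-\ka T)^{-1}\|\le2$,
\begin{equation}\label{That bounds}
\|\hT\one_u\|\le2\sqrt B\quad\text{and}\quad\|\hT J\one_u\|\le2\sqrt B,
\qquad u\in V.
\end{equation}

\section{Currents and backbones}\label{sec currents}

A \emph{current} is a family $n=(n_e)$ of non-negative integers indexed
by the pairs. Its set of \emph{sources} $\partial n$ consists of the
points $x$ for which $\sum_yn_{xy}$ is odd, and its weight for a coupling
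$W$ is $w_W(n)=\prod_eW_e^{n_e}/n_e!$. We abbreviate $\{x\}\sd\{y\}$ to
$x\sd y$. Expanding the exponential in \eqref{def Z} gives the absolutely
convergent series
\[
Z(W)=\sum_{\partial n=\emptyset}w_W(n),\qquad
Z(J)\,T_J(x,y)=\sum_{\partial n=x\sd y}w_J(n).
\]
If $\one_e$ is the current with one unit on $e$, then for $n_e\ge1$
\begin{equation}\label{remove}
n_e\,w_W(n)=W_e\,w_W(n-\one_e),\qquad
\partial(n-\one_e)=\partial n\sd e .
\end{equation}
We refer to a use of \eqref{remove} as \emph{removing a unit from $e$}.

Given a current $m$ and $H\subset V$, we write $x\conn{H}y$ if $x$ and
$y$ are joined by a path, possibly of length zero, that stays in $H$ and
uses only pairs with $m_e>0$. For $S\subset V$, let $C_m(S)$ be the set
of points joined in this way, within $V$, to some point of $S$.

\subsection{Switching}
For two ferromagnetic couplings $J^1,J^2$ and a function $\Phi\ge0$ of
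two currents, put
\[
\E^{A_1,A_2}[\Phi]=\frac1{Z(J^1)Z(J^2)}
\sum_{\partial n_1=A_1,\ \partial n_2=A_2}
w_{J^1}(n_1)\,w_{J^2}(n_2)\,\Phi(n_1,n_2).
\]
Then $\E=\E^{\emptyset,\emptyset}$ is an expectation, that of the
\emph{double current}. Under this sign, connections and the sets $C(S)$
always refer to $n_1+n_2$. We need the switching lemma of \cite{GHS70}
for couplings that agree only on a part of $V$; compare \cite{ADS15}.

\begin{lem}\label{lem switch}
Suppose that $J^1|_H=J^2|_H$ and let $x,y\in H$. If $\Phi$ depends only
on $n_1+n_2$, then
\[
\E^{A_1,A_2}\big[\Phi\,\one\{x\conn{H}y\}\big]
=\E^{A_1\sd(x\sd y),\,A_2\sd(x\sd y)}\big[\Phi\,\one\{x\conn{H}y\}\big].
\]
\end{lem}

\begin{proof}
Both sides involve only currents $m=n_1+n_2$ with
$\partial m=A_1\sd A_2$ and $x\conn{H}y$. Fix such an $m$, together with
the values of $n_1$ on the pairs not contained in $H$. The weight is then
a constant times $\prod_{e\subset H}\binom{m_e}{n_{1,e}}$. So each side
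counts the subgraphs, with a prescribed set of vertices of odd degree, of
the multigraph on $H$ that has $m_e$ edges on each pair $e$. Taking the
symmetric difference with a fixed path from $x$ to $y$ is a bijection
between the two families.
\end{proof}

\subsection{Backbones}
We use a variant of the backbone of \cite{Ai82} that weakens the
couplings along its way instead of deleting them. It is close to the
random walk representations of \cite{BFS82, ST16}.

Let $0\le J'\le J$. For $u\in V$ and $t\in[0,1]$, let $(J')^{u,t}$ be
obtained from $J'$ by multiplying the row and the column of $u$ by $t$. A
\emph{timed walk} is a sequence
$\ga=(u_0,t_0,u_1,\dots,t_{k-1},u_k)$, $k\ge0$, with $u_i\in V$,
$u_{i+1}\ne u_i$ and $t_i\in[0,1]$. We associate to it the couplings
\[
J'_0=J',\qquad J'_{i+1}=(J'_i)^{u_i,t_i},\qquad (J')^\ga=J'_k,
\]
and the current $n_\ga=\sum_{i<k}\one_{\{u_i,u_{i+1}\}}$. Note that
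$(J')^\ga\le J'$, with equality on the pairs that contain no point of
$\ga$. Timed walks carry the measure
\[
\rho_{J'}(d\ga)=\frac{Z((J')^\ga)}{Z(J')}
\prod_{i<k}(J'_i)_{u_iu_{i+1}}\,dt_i ,
\]
where the points $u_i$ are summed over. Under concatenation,
\begin{equation}\label{concat}
\rho_{J'}\big(d(\ga\ga')\big)=\rho_{J'}(d\ga)\,\rho_{(J')^\ga}(d\ga').
\end{equation}
Let $\cW(u,x)$ be the set of timed walks that start at $u$ and end at
their first visit to $x$. If $u=x$, it consists of the walk of length
zero.

\begin{lem}\label{lem backbone}
For every function $\Phi\ge0$ of a current,
\[
\sum_{\partial n=u\sd x}\frac{w_{J'}(n)}{Z(J')}\,\Phi(n)
=\int_{\cW(u,x)}\rho_{J'}(d\ga)
\sum_{\partial n=\emptyset}\frac{w_{(J')^\ga}(n)}{Z((J')^\ga)}\,
\Phi(n+n_\ga).
\]
In particular, $\rho_{J'}(\cW(u,x))=T_{J'}(u,x)$.
\end{lem}

\begin{proof}
There is nothing to prove if $u=x$. Otherwise $u$ is a source, so that
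$d(n)=\sum_yn_{uy}\ge1$. Insert the factor $1=\sum_yn_{uy}/d(n)$ and
remove a unit from $\{u,y\}$. The new current $n'$ satisfies
$1/d(n)=\int_0^1t^{d(n')}dt$ and
$t^{d(n')}w_{J'}(n')=w_{(J')^{u,t}}(n')$. Hence
\[
\sum_{\partial n=u\sd x}w_{J'}(n)\Phi(n)
=\sum_yJ'_{uy}\int_0^1dt\sum_{\partial n'=y\sd x}
w_{(J')^{u,t}}(n')\,\Phi(n'+\one_{\{u,y\}}).
\]
Repeat this step in the terms with $y\ne x$. If $\Phi$ vanishes on the
currents with more than $N$ units, no such term is left after $N$ steps,
and the formula follows. The general case is obtained by monotone
convergence.
\end{proof}

For $\ga\in\cW(u,x)$, let $\ga^\circ$ be the set of points of $\ga$ other
than $u$ and $x$.

\begin{lem}\label{lem chain}
Let $0\le J'\le J$ and $u,x,y\in V$. Then
\begin{gather}
\rho_{J'}\{\ga\in\cW(u,x):\ga\text{ visits }y\}\le T(u,y)\,T(y,x),
\label{chain 1}\\
\int_{\cW(u,x)}(1+\ka)^{|\ga^\circ|}\,\rho_{J'}(d\ga)\le\hT(u,x).
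\label{chain 2}
\end{gather}
\end{lem}

\begin{proof}
Let $v_1,\dots,v_r$ be distinct points different from $v_0=u$ and
$v_{r+1}=x$. Consider the walks of $\cW(u,x)$ that visit all of them,
with the first visits in this order. Cutting at these first visits gives
pieces in $\cW(v_i,v_{i+1})$. We use \eqref{concat} and integrate over
the pieces, beginning with the last one. All couplings that occur are at
most $J$. So, by Lemma~\ref{lem backbone} and Fact~\ref{fact ineq}, these
walks have measure at most $\prod_{i=0}^rT(v_i,v_{i+1})$. The case $r=1$
gives \eqref{chain 1}, which is clear if $y\in\{u,x\}$. For
\eqref{chain 2}, write
$(1+\ka)^{|\ga^\circ|}=\sum_{R\subset\ga^\circ}\ka^{|R|}$ and order each
set $R$ by first visits.
\end{proof}

\section{Exponential tails}\label{sec tails}

Exploring a backbone weakens the couplings of one current and not those
of the other. We therefore work with the following class of pairs of
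couplings.

\begin{dfn}
A triple $(J^1,J^2,S)$ is \emph{admissible} if $0\le J^1,J^2\le J$, if
$\emptyset\ne S\subset V$ and if
$J^1|_{V\setminus S}=J^2|_{V\setminus S}$. For $\la,\mu\ge0$, we say that
$H(\la,\mu)$ holds if
\[
\E\big[e^{\la|C(S)|}\big]\le e^{\mu|S|}
\quad\text{for every admissible triple.}
\]
\end{dfn}

A triple remains admissible when $S$ is enlarged. The first lemma
transfers the property $H$ to currents with sources.

\begin{lem}\label{lem two}
Suppose that $H(\la,\mu)$ holds and that $e^\mu\le1+\ka$. If
$(J^1,J^2,S)$ is admissible and $p,p',q,q'\in S$, then
\[
\E^{p\sd p',\,q\sd q'}\big[e^{\la|C(S)|}\big]
\le e^{\mu|S|}\,\hT(p,p')\,\hT(q,q').
\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem backbone} to each of the two currents. This produces
walks $\ga_1\in\cW(p,p')$, $\ga_2\in\cW(q,q')$ and sourceless currents
$n_1,n_2$ with couplings $(J^1)^{\ga_1}$, $(J^2)^{\ga_2}$. The set
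$S'=S\cup\ga_1^\circ\cup\ga_2^\circ$ contains all points of both walks.
Therefore $((J^1)^{\ga_1},(J^2)^{\ga_2},S')$ is admissible, and
\[
C_{n_1+n_2+n_{\ga_1}+n_{\ga_2}}(S)\subset C_{n_1+n_2}(S').
\]
By $H(\la,\mu)$, the expectation over $n_1,n_2$ is at most
$e^{\mu|S'|}\le e^{\mu|S|}(1+\ka)^{|\ga_1^\circ|+|\ga_2^\circ|}$. Now use
\eqref{chain 2} for each walk.
\end{proof}

\begin{lem}\label{lem diff}
Under the same assumptions on $\la$ and $\mu$, every admissible triple
satisfies
\[
\E\big[|C(S)|\,e^{\la|C(S)|}\big]\le19B\,|S|\,e^{\mu|S|}.
\]
\end{lem}

\begin{proof}
Put $H=V\setminus S$. If $x\in C(S)\cap H$, follow a path from $x$ until
it first enters $S$. This shows that
\[
|C(S)|\le|S|+\sum_{u\in S}\ \sum_{x,y\in H}
(n_{1,uy}+n_{2,uy})\,\one\{x\conn{H}y\}.
\]
Consider the term with $n_{1,uy}$. Removing a unit from $\{u,y\}$ does
not affect connections within $H$, and it replaces $C(S)$ by
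$C(S\cup\{y\})$. With Lemmas~\ref{lem switch} and~\ref{lem two} we get
\begin{align*}
\E\big[n_{1,uy}\,\one\{x\conn{H}y\}\,e^{\la|C(S)|}\big]
&=J^1_{uy}\,\E^{u\sd y,\,\emptyset}
\big[\one\{x\conn{H}y\}\,e^{\la|C(S\cup\{y\})|}\big]\\
&\le J_{uy}\,\E^{u\sd x,\,y\sd x}\big[e^{\la|C(S\cup\{x,y\})|}\big]\\
&\le e^{\mu(|S|+2)}\,J_{uy}\,\hT(u,x)\,\hT(y,x).
\end{align*}
The term with $n_{2,uy}$ has the same bound. By \eqref{That bounds},
\[
\sum_{x,y}J_{uy}\,\hT(u,x)\,\hT(y,x)
\le\|\hT\one_u\|\,\|\hT J\one_u\|\le4B .
\]
Since $e^{\mu}\le1+\ka\le\frac32$, the total is at most
$(1+2\cdot\frac94\cdot4B)\,|S|e^{\mu|S|}$, and $B\ge1$.
\end{proof}

The left hand side in Lemma~\ref{lem diff} is the derivative of
$\E[e^{\la|C(S)|}]$ with respect to $\la$. Integrating it from $\la=0$
supplies the small factor that is needed to close the estimate. Put
\[
\la_0=\frac1{60MB}.
\]

\begin{prop}\label{prop tail}
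The property $H(\la,20B\la)$ holds for $0\le\la\le\la_0$.
\end{prop}

\begin{proof}
We have $e^{20B\la_0}=e^{1/(3M)}\le1+\frac4{9M}<1+\ka$. Let $\eta>0$ be
so small that $e^{20B\la_0+\eta}\le1+\ka$, and let $g(\la)$ be the
supremum of
\[
e^{-(20B\la+\eta)|S|}\,\E\big[e^{\la|C(S)|}\big]
\]
over all admissible triples. The logarithms of these functions of $\la$
have a common Lipschitz constant, because $V$ is finite. So $g$ is
continuous, and $g(0)=e^{-\eta}<1$.

Suppose that $g$ takes the value $1$ in $[0,\la_0]$, for the first time
at $\la_1$. Then $H(\la,20B\la+\eta)$ holds for $\la\le\la_1$, and
Lemma~\ref{lem diff} gives, for every admissible triple,
\[
\E\big[e^{\la_1|C(S)|}\big]
\le1+\int_0^{\la_1}19B|S|\,e^{(20B\la+\eta)|S|}\,d\la
\le\frac1{20}+\frac{19}{20}\,e^{(20B\la_1+\eta)|S|}.
\]
Hence $g(\la_1)\le\frac1{20}e^{-\eta}+\frac{19}{20}<1$, a contradiction.
It remains to let $\eta\to0$.
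\end{proof}

\section{Complexification of the couplings}\label{sec complex}

Let $W$ be a complex coupling with $|W|\le J$, and put
\[
D=|J-W|,\qquad R(U)=\frac{Z_U(W)}{Z_U(J)},\quad U\subset V .
\]
Fix $U\subset V$ and $v\in U$. In this section the double current has the
couplings $J^1=J|_U$ and $J^2=J|_{U\setminus\{v\}}$. So
$(J^1,J^2,\{v\})$ is admissible and $n_2$ vanishes on the pairs
containing $v$. Let $C=C(\{v\})$ and
\[
\theta_i=\prod_{e\subset C}\Big(\frac{W_e}{J_e}\Big)^{n_{i,e}},
\qquad i=1,2 .
\]
Pairs with $J_e=0$ carry no current and have $W_e=D_e=0$. They are
omitted from such products and from the sums below.

\begin{lem}\label{lem identity}
We have
\[
R(U)=\E\big[\theta_1R(U\setminus C)\big]\quad\text{and}\quad
R(U\setminus\{v\})=\E\big[\theta_2R(U\setminus C)\big].
\]
\end{lem}

\begin{proof}
Expand $Z_U(W)\,Z_{U\setminus\{v\}}(J)$ as a sum over pairs of sourceless
currents. Fix the set $C$ and the restrictions of both currents to the
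pairs contained in $C$. No current flows between $C$ and $U\setminus C$,
and on $U\setminus C$ the two currents are arbitrary sourceless ones.
Summing over them gives
\[
Z_{U\setminus C}(W)\,Z_{U\setminus C}(J)
=R(U\setminus C)\,Z_{U\setminus C}(J)^2 .
\]
Inside $C$, the weight is $\theta_1$ times the weight for the coupling
$J$. Comparing with the same expansion of
$Z_U(J)\,Z_{U\setminus\{v\}}(J)$ yields the first identity. For the
second one, start from $Z_U(J)\,Z_{U\setminus\{v\}}(W)$. The factor
coming from $U\setminus C$ is unchanged, since $v\in C$.
\end{proof}

\begin{lem}\label{lem theta}
We have $\E\big[|\theta_1-\theta_2|\,e^{\la_0|C|}\big]\le60B\,\|D\|$.
\end{lem}

\begin{proof}
All factors of $\theta_i$ have modulus at most one. Hence
\[
|\theta_1-\theta_2|\le|\theta_1-1|+|\theta_2-1|
\le\sum_{i=1,2}\ \sum_{e\subset C}\frac{D_e}{J_e}\,n_{i,e}.
\]
In the term $(i,e)$, remove a unit of $n_i$ from $e=\{x,x'\}$. Afterwards
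at least one of $x,x'$ is still connected to $v$, and the former set $C$
is $C(\{v,x,x'\})$. So the expectation to be estimated is at most
\begin{equation}\label{sum theta}
\sum_{i=1,2}\ \sum_{x\ne x'}D_{xx'}\,
\E^{A_1,A_2}\big[\one\{x\in C(\{v\})\}\,e^{\la_0|C(\{v,x,x'\})|}\big],
\end{equation}
where the sum is over ordered pairs $(x,x')$, $A_i=x\sd x'$ and
$A_{3-i}=\emptyset$. By Proposition~\ref{prop tail}, we can use
Lemma~\ref{lem two} with $\la=\la_0$ and $\mu=1/(3M)$, for which
$e^\mu\le\frac32$.

By that lemma and \eqref{That bounds}, the terms with $x=v$ contribute at
most
\[
2\Big(\frac32\Big)^2\,\hT(v,v)\sum_{x'}D_{vx'}\hT(v,x')\le18B\,\|D\| .
\]

Now let $x\ne v$ and put $H=V\setminus\{v\}$. Since $n_2$ vanishes at
$v$,
\[
\one\{x\in C(\{v\})\}\le\sum_{y\in H}n_{1,vy}\,\one\{x\conn{H}y\}.
\]
Remove a unit of $n_1$ from $\{v,y\}$, which produces a factor at most
$J_{vy}$. Then apply Lemma~\ref{lem switch} to $x$ and $y$, and drop the
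indicator. The sources become
\[
(v\sd x',\ x\sd y)\ \text{ if } i=1,\qquad
(v\sd x,\ x'\sd y)\ \text{ if } i=2,
\]
and the integrand becomes $e^{\la_0|C(\{v,x,x',y\})|}$. By
Lemma~\ref{lem two}, the symmetry of $D$ and \eqref{That bounds}, these
terms contribute at most
\[
2\Big(\frac32\Big)^4\sum_{x,x',y}\hT(v,x')\,D_{x'x}\,\hT(x,y)\,J_{yv}
\le\frac{81}8\,\|\hT\one_v\|\,\|D\|\,\|\hT J\one_v\|
\le\frac{81}2B\,\|D\| .
\]
Thus \eqref{sum theta} is at most $60B\|D\|$.
\end{proof}

\section{Analyticity: the finite case}\label{sec finite}

We can now run the induction on the volume.

\begin{prop}\label{prop induction}
Let $J$ be $(M,B)$--bounded and let $W$ be a complex coupling with
\[
|W|\le J\quad\text{and}\quad\absn{J-W}\le\frac1{7200\,MB^2}.
\]
Then, for every $U\subset V$ and every $v\in U$,
\begin{equation}\label{ratio}
R(U)\ne0\quad\text{and}\quad
\Big|\frac{R(U)}{R(U\setminus\{v\})}-1\Big|\le\frac{\la_0}2 .
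\end{equation}
\end{prop}

\begin{proof}
We have $R(\emptyset)=1$. Suppose that \eqref{ratio} holds for all proper
subsets of $U$, and let $v\in U$. Since $(1-\la_0/2)^{-1}\le e^{\la_0}$,
deleting the points of $C\setminus\{v\}$ one at a time gives
\[
|R(U\setminus C)|\le e^{\la_0|C|}\,|R(U\setminus\{v\})| .
\]
Subtract the two identities of Lemma~\ref{lem identity} and use
Lemma~\ref{lem theta}:
\[
\Big|\frac{R(U)}{R(U\setminus\{v\})}-1\Big|
\le\E\big[|\theta_1-\theta_2|\,e^{\la_0|C|}\big]
\le\frac{60B}{7200\,MB^2}=\frac{\la_0}2 .
\]
In particular $R(U)\ne0$.
\end{proof}

The condition $|W|\le J$ is removed by enlarging the real system.

\begin{thm}\label{thm finite}
Let $J$ be $(M,B)$--bounded and put
\[
\delta=\frac{10^{-7}}{MB^2}.
\]
Then $Z_U(J+K)\ne0$ for every $U\subset V$ and every complex coupling $K$
with $\absn{K}\le\delta$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem stable}, the coupling $\tilde J=J+|K|$ is
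$(2M,9B)$--bounded. The coupling $W=J+K$ satisfies $|W|\le\tilde J$ and
$|\tilde J-W|\le2|K|$. Since $2\cdot7200\cdot2\cdot81<10^7$,
Proposition~\ref{prop induction} applies to $\tilde J$ and $W$.
\end{proof}

If $Z_U(W)\ne0$, the average $\langle\cdot\rangle_{U,W}$ for a complex
coupling $W$ is defined by the usual quotient.

\begin{cor}\label{cor corr}
In the situation of Theorem~\ref{thm finite}, suppose that
$\absn{K}\le\delta/2$. Then
$|\langle\sg_A\rangle_{U,J+K}|\le(4/\delta)^{|A|/2}$ for every
$A\subset U$.
\end{cor}

\begin{proof}
The correlation vanishes if $|A|$ is odd. Otherwise split $A$ into
disjoint pairs $e_1,\dots,e_k$, and add $s\in\C$, $|s|\le\delta/2$, to
the coupling of each of them. This perturbation has norm $|s|$. It
multiplies the partition function by $(\cosh s)^kP(\tanh s)$, where
\[
P(\zeta)=\Big\langle\prod_{j=1}^k(1+\zeta\sg_{e_j})\Big\rangle_{U,J+K}.
\]
By Theorem~\ref{thm finite}, $P$ has no zero with $|\zeta|\le\delta/4$.
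Since $P(0)=1$ and $\deg P\le k$, the coefficient of $\zeta^k$ has
modulus at most $(4/\delta)^k$. This coefficient is
$\langle\sg_A\rangle_{U,J+K}$.
\end{proof}

\section{Analyticity: the infinite case}\label{sec infinite}

From now on $V$ is countably infinite and $J$ is ferromagnetic with
$\|J\|<\infty$. Let $T_{U,J}$ be the two-point matrix of the finite
system on $U$. Its entries increase with $U$ to those of $T_J$, so that
$\|T_J\|=\sup_U\|T_{U,J}\|$.

\begin{proof}[Proof of Theorem~\ref{thm intro 2}]
If (a) holds, then every finite system is $(M,B)$--bounded with
$M=\|T_J\|$ and $B=(1+\|J\|)^2M^2$. Theorem~\ref{thm finite} gives (b)
with the stated $\delta$.

Suppose that (b) holds with $\delta\le1$. Let $U$ be finite, let $f$ be a
real unit vector on $U$, and put $X=\sum_uf_u\sg_u$ and
$\varphi(z)=\langle\cosh2zX\rangle_{U,J}$. The rows of $J$ are square
summable. So we can choose two points $p,q\notin U$ such that the part of
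$J|_{U\cup\{p,q\}}$ carried by the pairs that meet $\{p,q\}$ has norm at
most $\delta/4$. Let $K$ be the coupling that cancels this part and then
puts $zf_u$ on $\{p,u\}$ and on $\{q,u\}$, for each $u\in U$, and $s$ on
$\{p,q\}$. If $|z|,|s|\le\delta/4$, then
$\absn{K}\le(2+\sqrt2)\delta/4\le\delta$. Summing over $\sg_p$ and
$\sg_q$, we get
\[
0\ne Z_{U\cup\{p,q\}}(J+K)
=\tfrac12Z_U(J)\big(e^s\varphi(z)+e^{-s}\big).
\]
The values of $e^{-2s}$ cover the closed disk of radius $\delta/4$ about
$1$. Therefore $|1+\varphi(z)|\ge\delta/4$ for $|z|\le\delta/4$. Since
\[
\frac1{1+\varphi(z)}
=\frac12-\frac12\langle X^2\rangle_{U,J}\,z^2+O(z^4),
\]
Cauchy's estimate gives $\langle X^2\rangle_{U,J}\le2(4/\delta)^3$.
Taking the supremum over $f$ and $U$ proves
$\|T_J\|\le128\,\delta^{-3}$.
\end{proof}

We now introduce the inverse temperature. The \emph{$\ell^2$ threshold}
of $J$ is
\[
\beta_2=\sup\{\beta\ge0:\|T_{\beta J}\|<\infty\}.
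\]
Lemma~\ref{lem stable}, applied in finite volume, shows that
\begin{equation}\label{open}
\beta_2\ge\beta+\frac1{\|J\|\,\|T_{\beta J}\|}\qquad
\text{whenever }\|T_{\beta J}\|<\infty .
\end{equation}

\begin{thm}\label{thm analyticity}
Let $J$ be ferromagnetic with $\|J\|<\infty$.
\begin{enumerate}
\item For every $\beta_0<\beta_2$ there is a complex neighborhood
$\Omega$ of $[0,\beta_0]$ such that $Z_U(zJ)\ne0$ for all $z\in\Omega$
and all finite $U\subset V$.
\item For every finite $A\subset V$, the correlation
$\beta\mapsto\langle\sg_A\rangle_{\beta J}$ of the free state is real
analytic on $[0,\beta_2)$.
\item For any non-empty finite sets $U_n$, the pressures
$|U_n|^{-1}\log Z_{U_n}(\beta J)$ have subsequences that converge on
$[0,\beta_2)$, and every limit is real analytic.
\end{enumerate}
\end{thm}

\begin{proof}
All finite systems with coupling $\beta J$, $\beta\le\beta_0$, are
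$(M,B)$--bounded with the same constants. Let $\delta$ be given by
Theorem~\ref{thm finite} and let $\Omega$ be the set of points whose
distance to $[0,\beta_0]$ is less than $\delta/(2+2\|J\|)$. Writing
$zJ=\beta J+(z-\beta)J$, we obtain (1).

By Corollary~\ref{cor corr}, the holomorphic functions
$z\mapsto\langle\sg_A\rangle_{U,zJ}$ are bounded on $\Omega$, uniformly
in $U\supset A$. They converge on $[0,\beta_0]$ as $U$ increases to $V$.
Vitali's theorem gives (2).

Since $\Omega$ is convex, $|U|^{-1}\log Z_U(zJ)$ has a holomorphic branch
on $\Omega$ that vanishes at $0$. Its real part is at most
$\frac12|z|\,\|J\|$. These branches thus form a locally bounded family,
and Montel's theorem gives (3).
\end{proof}

\begin{rem}
On a regular tree of degree at least three, $\beta_2$ is finite but the
free state is analytic at all temperatures. So $\beta_2$ need not be a
singularity when only the temperature varies. By
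Theorem~\ref{thm intro 2}, it is exactly the point where stability under
all small perturbations is lost.
\end{rem}

\begin{rem}
For the nearest neighbor model on $\Z^d$, $d\ge2$, let $\chi(\beta)$ be
the susceptibility. By Example~\ref{exam}(ii) and
Theorem~\ref{thm finite}, no finite volume has a zero within distance
$c_d\,\chi(\beta)^{-3}$ of a point $\beta<\beta_c$. If $d\ge5$, the
bubble diagram is bounded up to $\beta_c$ and
$\chi(\beta)\le C_d/(\beta_c-\beta)$, by \cite{FSS76, Ai82}. The radius
then improves to $c_d(\beta_c-\beta)$. Hence there is a cone with vertex
$\beta_c$, opening towards high temperatures, that is free of zeros near
its vertex.
\end{rem}

\section{Hyperbolic groups}\label{sec hyperbolic}

Let $\Gamma$ be a non-elementary hyperbolic group with identity $o$, and
let $J$ be the adjacency matrix of one of its Cayley graphs. We write $d$
for the word metric, $|x|=d(o,x)$, and
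$(x|y)=\frac12(|x|+|y|-d(x,y))$ for the Gromov product. There is an
integer $h\ge1$ such that
\begin{equation}\label{hyp}
(x|z)\ge\min\{(x|y),(y|z)\}-h,\qquad x,y,z\in\Gamma ;
\end{equation}
see \cite{GH90} for background. The critical point
$\beta_c\in(0,\infty)$ is the infimum of those $\beta$ for which the plus
state has positive magnetization. We use two published results.

\begin{fact}[\cite{ABF87, DT16}]\label{fact sharp}
On a locally finite transitive graph,
$\sum_xT_{\beta J}(o,x)<\infty$ for every $\beta<\beta_c$.
\end{fact}

\begin{fact}[Rapid decay, \cite{Jo90, Ha88}]\label{fact RD}
There are constants $C,k$ with the following property. If $f$ is a
function on $\Gamma$ supported in $\{|x|\le n\}$, the operator with
kernel $f(x^{-1}y)$ has norm at most $C(1+n)^k\|f\|$ on
$\ell^2(\Gamma)$.
\end{fact}

In the next two subsections $\beta\in[\beta_c/2,\beta_c)$, and
\emph{no constant depends on $\beta$}. Put $\tau(x)=T_{\beta J}(o,x)$ and
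$\chi=\sum_x\tau(x)<\infty$. By Fact~\ref{fact ineq},
\begin{equation}\label{super}
\tau(xy)\ge\tau(x)\tau(y)\quad\text{and}\quad
\tau(x)\ge\big(\tanh(\beta_c/2)\big)^{|x|}.
\end{equation}
Our use of supermultiplicativity and of barriers is adapted from
Gou\"ezel's study of the Green function \cite{Go14}.

\subsection{Tubes}
For $x,y\in\Gamma$ put $r_x(y)=|y|-(y|x)\ge0$. Up to a bounded error,
this is the distance from $y$ to a geodesic between $o$ and $x$. We show
that the level sets of $r_x$ have bounded weight. The first step is a
standard ping-pong statement.

\begin{lem}\label{lem connector}
There are a finite set $F\subset\Gamma$ and a constant $C_1$ such that,
for all $a,a',g\in\Gamma$, some $s\in F$ satisfies $(a|sg)\le C_1$ and
$(a'|sg)\le C_1$.
\end{lem}

\begin{proof}
Since $\Gamma$ is non-elementary, it has four elements of infinite order
whose eight fixed points at infinity are distinct. Taking high powers, we
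find a constant $C$ and elements $s_1,\dots,s_4$ with $|s_i|>2C+3h$ such
that $(s_i|s_j)\le C$ and $(s_i^{-1}|s_j^{-1})\le C$ for $i\ne j$. By
\eqref{hyp}, each of the numbers $(a|s_i)$, $(a'|s_i)$ and
$(g|s_i^{-1})$ exceeds $C+h$ for at most one $i$. Choose $s=s_i$ for
which none of them does. Then $(s|sg)=|s|-(g|s^{-1})>C+2h$. From
$(a|s)\ge\min\{(a|sg),(sg|s)\}-h$ we get $(a|sg)\le C+2h$, and the same
holds for $a'$.
\end{proof}

\begin{lem}\label{lem tube}
There is a constant $C_2$ such that, for all $x\in\Gamma$ and $r\ge0$,
\[
\sum_{y:\ r\le r_x(y)<r+1}\tau(y)\le C_2 .
\]
In particular, taking $x=o$, we have $\sum_{|y|=n}\tau(y)\le C_2$ for
all $n$.
\end{lem}

\begin{proof}
Let $Y$ be the set over which we sum. For $(y,g)\in Y\times\Gamma$,
choose $s\in F$ by Lemma~\ref{lem connector} with $a=y^{-1}$ and
$a'=y^{-1}x$, and put $z=ysg$. Then
\[
|z|=|y|+|sg|-\alpha,\qquad d(x,z)=d(x,y)+|sg|-\alpha'
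\]
with $\alpha,\alpha'\in[0,2C_1]$. Consequently
\[
|(z|x)-(y|x)|\le C_1\quad\text{and}\quad(y|z)\ge|y|-C_1 .
\]
Suppose that $(y,g)$ and $(y',g')$ give the same $z$. Since
$|y|=(y|x)+r_x(y)$, the first inequality shows that $|y|$ and $|y'|$
differ by at most $2C_1+1$. The second one and \eqref{hyp} give
$(y|y')\ge\min\{|y|,|y'|\}-C_1-h$. Hence $d(y,y')\le4C_1+2h+1$. As $y$,
$s$ and $z$ determine $g$, each $z$ has at most $N$ preimages, where $N$
depends only on the Cayley graph.

By \eqref{super} there is a constant $c>0$ with
$\tau(z)\ge c\,\tau(y)\tau(g)$. Summing over $(y,g)$, we get
$c\,\chi\sum_{y\in Y}\tau(y)\le N\chi$, and we can divide by $\chi$.
\end{proof}

\subsection{Decay up to the critical point}
Fix $\ep>0$ with $e^{2\ep h}\le2$ and put $q(y,z)=e^{-\ep(y|z)}$. We
recall the chain inequality behind visual metrics:
\begin{equation}\label{frink}
q(y_0,y_m)\le2\sum_{i=1}^mq(y_{i-1},y_i),\qquad m\ge1 .
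\end{equation}
To prove it by induction, let $\Sigma$ be the sum on the right. Cut the
chain at one link so that the parts before and after this link, which may
be empty, have sum at most $\Sigma/2$. This reduces it to at most three
links, each with $q\le\Sigma$, and two applications of \eqref{hyp} give
$q(y_0,y_m)\le e^{2\ep h}\Sigma$.

\begin{lem}\label{lem path}
Let $L\ge1$ be an integer, $\ell=L(h+1)$ and $|x|\ge\ell$. The set $P$ of
vertices of any path from $o$ to $x$ satisfies
\[
\sum_{y\in P,\ (y|x)\le\ell}e^{-\ep r_x(y)}\ge c_1L,
\qquad c_1=\tfrac12e^{-\ep(h+1)} .
\]
\end{lem}

\begin{proof}
We may assume that the path $y_0=o,y_1,\dots,y_m=x$ is self-avoiding. The
numbers $p_i=(y_i|x)$ go from $0$ to $|x|$ in steps of size at most one.
Let $j$ be one of $0,h+1,\dots,(L-1)(h+1)$. Let $b$ be the first index
with $p_b>j+h$, and let $a<b$ be the last index before it with
$p_a\le j$. Then $p_i\in(j,j+h+1]$ for $a<i\le b$, and \eqref{hyp} forces
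$(y_a|y_b)\le j+h$. For these $i$ we also have
\[
(y_{i-1}|y_i)\ge|y_i|-1\ge r_x(y_i)+j-1 .
\]
Now \eqref{frink}, applied to $y_a,\dots,y_b$, gives
$\sum_{a<i\le b}e^{-\ep r_x(y_i)}\ge c_1$. The $L$ intervals $(j,j+h+1]$
are disjoint and contained in $(0,\ell]$, so we can add these
inequalities.
\end{proof}

\begin{prop}\label{prop threshold}
We have $\beta_2>\beta_c$.
\end{prop}

\begin{proof}
Let $L$, $\ell$ and $x$ be as in Lemma~\ref{lem path}, and let $U$ be a
finite set containing $o$ and $x$. For the coupling $\beta J|_U$, almost
every walk of $\cW(o,x)$ is a path in the Cayley graph. Integrate the
inequality of Lemma~\ref{lem path} over these walks, use
Lemma~\ref{lem backbone} and \eqref{chain 1}, and let $U$ increase to
$\Gamma$. This gives
\[
c_1L\,\tau(x)\le\sum_{y:\ (y|x)\le\ell}
e^{-\ep r_x(y)}\,\tau(y)\,\tau(y^{-1}x).
\]
In this sum $d(y,x)=|x|+|y|-2(y|x)\ge|x|-\ell$. Put
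$t_n=\sup_{|x|\ge n}\tau(x)$. By Lemma~\ref{lem tube},
\[
t_n\le\frac{C_2}{c_1L\,(1-e^{-\ep})}\,t_{n-\ell},\qquad n\ge\ell .
\]
Choose $L$ so large that the factor is at most $\frac12$. Then
$t_n\le2^{-\lfloor n/\ell\rfloor}$, and Lemma~\ref{lem tube} gives
$\sum_{|y|=n}\tau(y)^2\le C_2\,2^{-\lfloor n/\ell\rfloor}$. Applying
Fact~\ref{fact RD} on each sphere, we obtain
\[
\|T_{\beta J}\|\le C\sqrt{C_2}\,
\sum_{n\ge0}(1+n)^k\,2^{-\lfloor n/\ell\rfloor/2}=:M<\infty .
\]
The constant $M$ does not depend on $\beta\in[\beta_c/2,\beta_c)$.
Letting $\beta\to\beta_c$ in \eqref{open}, we conclude that
$\beta_2\ge\beta_c+1/(M\|J\|)$.
\end{proof}

\subsection{Conclusion}
Combining the last proposition with Section~\ref{sec infinite} gives the
following description of the model near its critical point.

\begin{thm}\label{thm main}
Let $J$ be the adjacency matrix of a Cayley graph of a non-elementary
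hyperbolic group. Then $\beta_c<\beta_2$, and the following hold.
\begin{enumerate}
\item Every point of $[0,\beta_2)$, in particular $\beta_c$, has a
complex neighborhood in which no partition function $Z_U(zJ)$ of a finite
set $U$ vanishes.
\item The correlations of the free state, and all limits of finite volume
pressures, are real analytic on $[0,\beta_2)$.
\item For $\beta_c<\beta<\beta_2$, the free state is the analytic
continuation of the unique high temperature state, and it is not the
average of the plus and minus states.
\end{enumerate}
\end{thm}

\begin{proof}
The inequality is Proposition~\ref{prop threshold}. Items (1) and (2)
follow from Theorem~\ref{thm analyticity}, and (2) contains the first
half of (3). For $\beta>\beta_c$, the two-point function of the plus and
minus states is bounded below by the square of the spontaneous
magnetization, by Griffiths' inequality. For $\beta<\beta_2$, that of the
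free state is square summable. This proves the second half.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm intro 1}]
Take $\beta_*=\beta_2$ in Theorem~\ref{thm main}.
\end{proof}

Hyperbolicity entered only through Proposition~\ref{prop threshold}. The
conclusions of Theorem~\ref{thm main} therefore hold on every locally
finite transitive graph with $\beta_c<\beta_2$. We do not address here
whether all nonamenable transitive graphs have this property.

\end{document}
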